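# The quenched invariance principle for random walks with a cycle representation under first moment conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the quenched invariance principle for random walks in ergodic doubly stochastic environments on $\mathbb Z^d$, assuming only irreducibility, a finite annealed second moment, the $H_{-1}$ condition and a positive effective conductivity. This covers cycles of unbounded length with unbounded and degenerate weights. It also covers, in every dimension, random conductances that are integrable together with their inverses. For cycles of bounded length, positive effective conductivity is necessary as well as sufficient. For reversible walks it can be dropped if degenerate limits are allowed.

**Résumé.** Nous démontrons le principe d'invariance presque sûr en milieu ergodique bistochastique sous des hypothèses d'irréductibilité, de moment d'ordre deux, de type $H_{-1}$ et de conductivité effective positive. Cette dernière condition est nécessaire pour des cycles de longueur bornée. Dans le cas réversible, on peut l'omettre si l'on admet une limite dégénérée.

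## 1. Introduction and summary

This paper concerns the following random walks in random environments (RWRE's) on $\mathbb Z^d$, $d\ge1$.

Let $(T_x)_{x\in\mathbb Z^d}$ be a measurable action of $\mathbb Z^d$ on a probability space $(\Omega,\mathcal F,\mathbb P)$. A *cycle* of *length* $n$ is a sequence $(z_0,\dots,z_n)$ in $\mathbb Z^d$ with $z_n=z_0$ and no other repetition. Given countably many cycles $C_i$ of lengths $n_i$ and random variables $W_i\ge0$, put

$$c_z(\omega):=\sum_i\sum_{x\in\mathbb Z^d}W_i(T_x\omega)\,\mathbf 1_{\{(0,z)\text{ is a directed edge of }C_i+x\}}.\tag{1.1}$$

We call (1.1) a *cycle representation*. With $c_z^*:=c_{-z}\circ T_z$, it implies

$$M:=\sum_zc_z=\sum_zc_z^*.\tag{1.2}$$

More generally, we admit every family of random variables $c_z\geq 0$ that is *doubly stochastic*, meaning that (1.2) holds. The family is *reversible* if $c_z=c_z^*$ for all $z$.

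Put $s_z:=(c_z+c_z^*)/2$. The *graph of the environment* $\omega$ has the vertex set $V(\omega):=\{x:M(T_x\omega)>0\}$, and its edges are the pairs $\{x,x+z\}$ with $s_z(T_x\omega)>0$. If $0\in V(\omega)$, let $P_{0,\omega}$ be the law of the Markov chain $(X_n)$ which starts at $0$ and moves from $x$ to $x+z$ with probability $p_z(T_x\omega)$, where $p_z:=c_z/M$.

*Assumptions.* Below, $u$ ranges over the bounded random variables, and $\nabla_zu:=u\circ T_z-u$.

(a) *$\mathbb P$ is invariant and ergodic under $(T_x)_{x\in\mathbb Z^d}$, and the graph of the environment is a.s. non-empty and connected.*

(b) $\mathbb E\sum_z(1+|z|^2)c_z<\infty$.

(c) *($H_{-1}$ condition.) There is $K<\infty$ such that $|\mathbb E[u\sum_zzc_z]|^2\le K\,\mathbb E\sum_zs_z(\nabla_zu)^2$ for all $u$.*

(d) *(Positive effective conductivity.) For every $\xi\in\mathbb R^d\setminus\{0\}$,*

$$\sigma(\xi):=\inf_u\,\mathbb E\sum_zs_z\,(\xi\cdot z+\nabla_zu)^2>0.$$

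*Examples.* If $\mathbb P$ is invariant and ergodic, the following models satisfy (a)–(d). This is checked in Appendix B.

(i) *Cycles of unbounded length.* The weights are given by (1.1), and

$$\sum_in_i\big(1+\operatorname{diam}(C_i)^2\big)\,\mathbb EW_i<\infty,\qquad\mathbb E[1/s_{e_k}]<\infty\quad(k=1,\dots,d).\tag{1.3}$$

(ii) *Random conductances, possibly of long range.* The weights are reversible, (b) holds, and $\mathbb E[1/c_{e_k}]<\infty$ for all $k$.

(iii) *Divergence-free drifts.* The walk has nearest-neighbor steps, and $c_z-s_z=\sum_{|y|=1}h_{z,y}$ for a stream tensor $h$. In particular, $h_{z,-y}\circ T_y=-h_{z,y}$. The variables $s_y$, $1/s_y$ and $h_{z,y}^2/s_y$ are integrable.

(iv) *The models of Deuschel and Kösters* [16]. There are finitely many cycles, $M$ is bounded away from $0$ and $\infty$, and each neighbor is reached in a bounded number of steps with uniformly positive probability.

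(v) *The triangle triangle model*, which is excluded in [16]. Each unit square of $\mathbb Z^2$ is cut along its rising diagonal. One of the two triangles is chosen in an i.i.d. way, each with positive probability, and carries a cycle of weight one.

We say that the *quenched invariance principle* holds with covariance matrix $A$ if, for $\mathbb P$-a.e. $\omega$ with $M(\omega)>0$, the polygonal interpolation of $k/n\mapsto X_k/\sqrt n$ converges in law under $P_{0,\omega}$ to a centered Brownian motion with covariance matrix $A$. The topology is that of locally uniform convergence. Our main result is the following.

**Theorem 1.1.** *Under Assumptions* (a)–(d), *the quenched invariance principle holds with the deterministic non-degenerate covariance matrix* (5.1).

For cycles of bounded length, Assumption (d) is the exact condition.

**Theorem 1.2.** *Suppose that the RWRE has a cycle representation with $\sup_in_i<\infty$, and that* (a) *and* (b) *hold. Then the following are equivalent:*

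1. *Assumption* (d) *holds.*
2. *The quenched invariance principle holds with a non-degenerate covariance matrix.*
3. *There is no $\xi\ne0$ such that $\xi\cdot X_n/\sqrt n\to0$ in probability under the annealed law $\int P_{0,\omega}\,\mathbb P(d\omega\mid M>0)$.*

For reversible walks, convergence requires no lower bound on the weights.

**Theorem 1.3.** *Suppose that the weights are reversible and that* (a) *and* (b) *hold. Then the quenched invariance principle holds with the possibly degenerate covariance matrix given by $\xi\cdot A\xi=\sigma(\xi)/\mathbb EM$.*

For model (iv), Theorem 1.1 is due to Deuschel and Kösters [16], who built on Sidoravicius and Sznitman [26] and assumed ergodicity in each coordinate direction. Deuschel, Slowik and Weng [17] treated nearest-neighbor cycles of unbounded length. They assume

$$\sum_{i,x}n_i^2\,(W_i\circ T_x)\mathbf 1_{\{0\in C_i+x\}}\in L^p,\qquad1/s_{e_k}\in L^q,\qquad\frac1p+\frac1q<\frac2d.$$

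Condition (1.3) already follows from the first two of these with $p=q=1$. The exponent $2$ in (1.3) cannot be lowered (Example B.3).

For model (ii), the invariance principle in $\mathbb P$-probability goes back to [14, 20]. For nearest-neighbor conductances with $c_{e_k}\in L^p$ and $1/c_{e_k}\in L^q$, the quenched statement was proved by Biskup [9] for $p=q=1$ and $d\le2$, by Andres, Deuschel and Slowik [4] for $1/p+1/q<2/d$, and by Bella and Schäffner [7] for $1/p+1/q<2/(d-1)$. Long-range jumps are treated in [10], and periodic diffusions under first moment conditions in [5]. The condition $p=q=1$ was expected to be optimal (see [3], Section 3.1), and Theorem 1.1 shows that it suffices in every dimension. By an example of Barlow, Burdzy and Timár [6] in continuous time, moments of order less than one do not suffice.

For model (iii) with $s$ bounded above and below, Kozma and Tóth [22] proved the central limit theorem in $\mathbb P$-probability for $h\in L^2$, and Tóth [27] proved the quenched central limit theorem for $h\in L^{2+\varepsilon}$. Under the conditions of (iii), Tóth [28] recently proved the theorem in $\mathbb P$-probability and left the quenched version to future work.

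Several of these papers use the continuous-time walk with jump rates $c_z$. Our theorems transfer to it by a time change: by the ergodic theorem, its $n$th jump time is a.s. asymptotic to $n\,\mathbb P(M>0)/\mathbb EM$.

The proof of Theorem 1.3 also yields the quenched form of the Kipnis–Varadhan theorem for general reversible chains (Remark 6.2). We do not settle the case of a non-reversible walk for which (d) fails, beyond what Theorem 1.2 says about it.

We use the corrector method of Kozlov [21]. Under our assumptions the corrector need not be sublinear everywhere [10], and Gaussian heat kernel bounds are not available. Two ingredients take their place.

- The corrector is sublinear on a stationary set of "good" sites. We deduce this from sublinearity in density, a notion used in [8], which we obtain from (d) alone. The argument is a dual variant of Allard's constancy lemma [2] (see also [15]).
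- Up to time $n$, the corrector varies by $o(\sqrt n)$ along the excursions from *any* stationary set of sites. This follows from Kac's formula and the forward–backward martingale decomposition of Lyons and Zheng [23].

Walks observed on a good set appear in [11, 24], where percolation estimates control the holes. The second ingredient makes such geometric information unnecessary.

Section 2 constructs the corrector, and Sections 3 and 4 provide the two ingredients. Theorems 1.1 and 1.2 are proved in Section 5, and Theorem 1.3 in Section 6. Appendix A contains an analytic lemma, and Appendix B deals with the examples.

## 2. The chain of environments and the corrector function

From now on (a) and (b) are in force, and we normalize the weights so that $\mathbb EM=1$. Let $d\mathbb Q:=M\,d\mathbb P$. This measure is equivalent to $\mathbb P(\,\cdot\mid M>0)$. We write $\mathbf P(d\omega,dX):=\mathbb Q(d\omega)P_{0,\omega}(dX)$, and we define $\mathbf P^*$ in the same way from $p_z^*:=c_z^*/M$. The norms $\|\cdot\|_1$ and $\|\cdot\|_2$ refer to $\mathbb Q$ or $\mathbf P$.

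The chain of environments $\overline\omega_n:=T_{X_n}\omega$ has the transition operator $Ru:=\sum_zp_z\,u\circ T_z$. Since $Mp_z=(Mp^*_{-z})\circ T_z$, the invariance of $\mathbb P$ gives the time reversal identity

$$\big(\overline\omega_n,(X_{n-k}-X_n)_{k\le n}\big)\text{ under }\mathbf P\ \overset{d}{=}\ \big(\omega,(X_k)_{k\le n}\big)\text{ under }\mathbf P^*.\tag{2.1}$$

In particular, $\mathbb Q$ is invariant for $R$.

A *field* is a family $F=(F_z)$ of random variables with $F_{-z}\circ T_z=-F_z$. We regard $F_z(T_x\omega)$ as its value on the directed edge $(x,x+z)$. Let $\mathcal H$ be the Hilbert space of fields with

$$\|F\|^2:=\mathbb E\sum_zs_zF_z^2=\mathbb E\sum_zc_zF_z^2=\mathbb E\sum_zc_z^*F_z^2<\infty,$$

and let $\mathcal H_\nabla$ be the closure of $\{\nabla u:u\text{ bounded}\}$. Since $\|\nabla u\|\le2\|u\|_2$, this closure contains $\nabla u$ for every $u\in L^2(\mathbb Q)$. By (b), the fields $\Pi^k_z:=z\cdot e_k$ belong to $\mathcal H$. Assumption (d) says that $\xi\cdot\Pi\notin\mathcal H_\nabla$ for $\xi\ne0$.

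The maps $DF:=\sum_zp_zF_z$ and $D_*F:=\sum_zp_z^*F_z$ are contractions from $\mathcal H$ to $L^2(\mathbb Q)$. By the invariance of $\mathbb P$,

$$\langle\nabla u,F\rangle=-2\,\mathbb E\Big[u\sum_zs_zF_z\Big]=-\langle u,DF+D_*F\rangle_{\mathbb Q},\qquad\|\nabla u\|^2=2\langle u,(I-R)u\rangle_{\mathbb Q}.\tag{2.2}$$

If $u$ is bounded and $Ru=u$, then $\|\nabla u\|=0$, so $x\mapsto u(T_x\omega)$ is constant on the connected set $V(\omega)$. This constant is a shift-invariant function of $\omega$, hence deterministic. It follows that the stationary sequence $(\overline\omega_n,X_{n+1}-X_n)$ is ergodic under $\mathbf P$. The same holds under $\mathbf P^*$.

Every $F\in\mathcal H_\nabla$ is an a.e. limit of gradients. Its sum along every closed path of the graph therefore vanishes a.s. Let $\pi(x)$ be the point of $V(\omega)$ nearest to $x\in\mathbb Z^d$, with ties broken lexicographically. Define $\psi_F(x,\omega)$ as the sum of $F$ along any path from $\pi(0)$ to $\pi(x)$. Then $\psi_F$ is linear in $F$, we have $|\psi_{\nabla u}|\le2\sup|u|$, and a.s.

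$$\psi_F(x+y,\omega)=\psi_F(x,\omega)+\psi_F(y,T_x\omega),\qquad\psi_F(z,\omega)=F_z(\omega)\ \text{ if }s_z(\omega)>0.\tag{2.3}$$

For $F\in\mathcal H$, let $\kappa(F)\in[0,\infty]$ be the least constant such that

$$|\langle u,DF\rangle_{\mathbb Q}|\le\kappa(F)\|\nabla u\|\qquad\text{for all }u\in L^2(\mathbb Q).$$

Assumption (c) says that $\kappa(\Pi^k)<\infty$ for all $k$. In the reversible case $D=D_*$, so (2.2) gives $\kappa(F)\le\|F\|/2$, and (c) is automatic.

**Lemma 2.1.** *Under* (c) *there exist $\chi^1,\dots,\chi^d\in\mathcal H_\nabla$ with $D(\Pi^k+\chi^k)=0$.*

**Proof.** Put $f:=D\Pi^k$, $\kappa:=\kappa(\Pi^k)$ and $u_\lambda:=(\lambda+I-R)^{-1}f$ for $\lambda>0$. By (2.2),

$$\lambda\|u_\lambda\|_2^2+\tfrac12\|\nabla u_\lambda\|^2=\langle u_\lambda,f\rangle_{\mathbb Q}\le\kappa\|\nabla u_\lambda\|.$$

Thus $\|\nabla u_\lambda\|\le2\kappa$, and $\|\lambda u_\lambda\|_2\to0$ as $\lambda\to0$. Let $\chi^k$ be a weak limit point of $\nabla u_\lambda$. Since $D\nabla u_\lambda=\lambda u_\lambda-f$ and $D$ is bounded, $D\chi^k=-f$. □

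The *corrector function* is $\chi(x,\omega):=(\psi_{\chi^k}(x,\omega))_{k\le d}$.

## 3. The bound on the excursions

For $F\in\mathcal H$, put $S_n(F):=\sum_{k<n}F_{X_{k+1}-X_k}(\overline\omega_k)$. If $F\in\mathcal H_\nabla$, then $S_n(F)=\psi_F(X_n,\omega)$.

Suppose that $\kappa(F)<\infty$. By the Riesz theorem and (2.2), there is $U\in\mathcal H_\nabla$ with $\|U\|=\kappa(F)$ and $DF=DU+D_*U$. Put $v:=D(F-U)=D_*U$. Then

$$S_n(F)=Y_n+\check Y_n+v(\overline\omega_0)-v(\overline\omega_n),\tag{3.1}$$

where

$$Y_n:=S_n(F-U)-\sum_{k=0}^{n-1}v(\overline\omega_k),\qquad\check Y_n:=S_n(U)+\sum_{k=1}^nv(\overline\omega_k).$$

Under $\mathbf P$, the process $Y$ is a martingale with stationary increments of variance at most $\|F-U\|^2$. The time reversal (2.1) turns $(\check Y_n-\check Y_{n-m})_{m\le n}$ into $(-Y_m^*)_{m\le n}$, where $Y_m^*:=S_m(U)-\sum_{k<m}v(\overline\omega_k)$. Under $\mathbf P^*$, the process $Y^*$ is a martingale with stationary increments of variance at most $\|U\|^2$.

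**Lemma 3.1.** *Suppose that $\kappa(F)\le L\|F\|$ for some constant $L$ and all $F\in\mathcal H_\nabla$. Then $\|S_n(F)\|_2=o(\sqrt n)$ for all $F\in\mathcal H_\nabla$.*

**Proof.** By (3.1), $\limsup n^{-1/2}\|S_n(F)\|_2\le(1+2L)\|F\|$. The left side is unchanged when $F$ is replaced by $F-\nabla u$ with $u$ bounded, and the right side can then be made arbitrarily small. □

**Proposition 3.2.** *Let $\kappa(F)<\infty$ and $\mathbb Q(G)>0$. Let $t(m)$ be the largest $k\le m$ with $\overline\omega_k\in G$, or $0$ if there is none. Then*

$$\max_{m\le n}|S_m(F)-S_{t(m)}(F)|=o(\sqrt n)\qquad\mathbf P\text{-a.s.}$$

**Proof.** Let $\tau:=\min\{n\ge1:\overline\omega_n\in G\}$, which is finite by ergodicity. Kac's formula states that

$$\mathbf E\Big[\mathbf 1_G(\omega)\sum_{k<\tau}g(\overline\omega_k,X_{k+1}-X_k)\Big]=\mathbf E\,g(\omega,X_1)\qquad\text{for }g\ge0.$$

Combining it with Doob's inequality for $Y_{m\wedge\tau}$, we get

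$$\mathbf E\Big[\mathbf 1_G\max_{m\le\tau}Y_m^2\Big]\le4\,\mathbf E\Big[\mathbf 1_G\sum_{k<\tau}(Y_{k+1}-Y_k)^2\Big]\le4\|F-U\|^2.$$

The event $\{\omega\in G,\tau=n\}$ is preserved by the reversal (2.1). Summing over $n$ and repeating the argument under $\mathbf P^*$ gives

$$\mathbf E\Big[\mathbf 1_G\max_{m\le\tau}(\check Y_\tau-\check Y_{\tau-m})^2\Big]=\mathbf E^*\Big[\mathbf 1_G\max_{m\le\tau}(Y_m^*)^2\Big]\le4\|U\|^2.$$

Kac's formula also gives $\mathbf E[\mathbf 1_G\max_{m<\tau}v(\overline\omega_m)^2]\le\|v\|_2^2$. By (3.1), the height $H_1:=\max_{m<\tau}|S_m(F)|$ of the first excursion is therefore square integrable under $\mathbf P(\,\cdot\mid\omega\in G)$.

The shift by $\tau$ preserves this conditional law. The heights $H_1,H_2,\dots$ of the successive excursions are thus identically distributed, and the Borel–Cantelli lemma gives $\max_{j\le n+1}H_j=o(\sqrt n)$. This proves the claim on $\{\omega\in G\}$.

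The claim holds for a trajectory as soon as it holds for that trajectory shifted to its first visit to $G$. By stationarity, the exceptional set is therefore covered by countably many null sets. □

## 4. The sublinearity of the corrector function on a good set

Let $B_r:=[-r,r)^d$. Sums and averages over $B_r$ refer to its lattice points. The letter $K$ denotes constants that depend only on $d$ and on the law of the weights.

**Proposition 4.1.** *Suppose that* (d) *holds, and let $F\in\mathcal H_\nabla$. Then $\mathbb P$-a.s.*

$$n^{-d}\sum_{x\in B_n}\min\{1,|\psi_F(x,\omega)|/n\}\longrightarrow0.$$

We need an averaging lemma. Call a sequence of functions $g_n:\mathbb Z^d\to\mathbb R$ *slowly varying* if it is uniformly bounded, $g_n$ vanishes outside $B_{3n}$, and $\sum_x|g_n(x+z)-g_n(x)|=o(n^d)$ for every $z$.

**Lemma 4.2.** *Let $a\in L^1(\mathbb P)$. For a.e. $\omega$, every slowly varying sequence satisfies*

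$$\sum_xg_n(x)\big(a(T_x\omega)-\mathbb Ea\big)=o(n^d).$$

**Proof.** If $a=u\circ T_z-u$ with $u$ bounded, the claim follows by summation by parts. By the mean ergodic theorem, finite sums of such functions are dense among the centered functions in $L^1(\mathbb P)$. By the pointwise ergodic theorem, an approximation error $a'$ contributes at most $K\sup_{n,x}|g_n(x)|\,\mathbb E|a'|$ to the upper limit of the normalized sum. □

**Proof of Proposition 4.1.** *Step 1. Flows.* By (d), the projections of $\Pi^1,\dots,\Pi^d$ onto $\mathcal H_\nabla^\perp$ are linearly independent. Hence there are $J^i\in\mathcal H_\nabla^\perp$ with $\langle J^i,\Pi^k\rangle=\delta_{ik}$. Put $j^i_z:=s_zJ^i_z$. By (2.2), (b) and the Cauchy–Schwarz inequality,

$$j^i_{-z}\circ T_z=-j^i_z,\quad\sum_zj^i_z=0,\quad\mathbb E\sum_z(1+|z|)|j^i_z|<\infty,\quad\mathbb E\sum_zz\,j^i_z=e_i.\tag{4.1}$$

*Step 2. Truncation.* Fix a large integer $\Lambda$ and a bounded $u$ such that $F':=F-\nabla u$ satisfies $\|F'\|\le\Lambda^{-2}$. Fix $\omega$ outside the null sets arising from the countably many applications of the ergodic theorem below. All $o(\cdot)$ terms refer to $n\to\infty$ with $\Lambda$ and $\omega$ fixed.

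Let $m_n$ be a median of $\psi_F(\cdot,\omega)$ on $B_n$, and put

$$f_n(x):=\min\{1,(\psi_{F'}(x,\omega)-m_n)^+/n\}.$$

By (2.3),

$$|f_n(x+z)-f_n(x)|\le\min\{1,|\psi_{F'}(z,T_x\omega)|/n\}.\tag{4.2}$$

Since $\mathbb E\min\{1,|\psi_{F'}(z,\cdot)|/r\}\to0$ as $r\to\infty$, the ergodic theorem gives

$$\sum_{x\in B_{4n}}|f_n(x+z)-f_n(x)|=o(n^d)\qquad\text{for every }z.\tag{4.3}$$

Extend $f_n$ to $\mathbb R^d$ so that it is constant on each cell $x+[0,1)^d$. Let $\theta$ be a smooth even probability density supported in the unit ball, and put $\theta_\ell:=\ell^{-d}\theta(\cdot/\ell)$. By (4.3), we may choose $\ell_n\to\infty$ so slowly that $\ell_n\le n/2$ and

$$\int_{B_{2n}}|f_n*\theta_{\ell_n}-f_n|\,dy=o(n^d).\tag{4.4}$$

*Step 3. Test functions.* Let $\bar f_n$ be the average of $f_n$ over $B_n$, and put $h_n(y):=(f_n(ny)-\bar f_n)\mathbf 1_{B_1}(y)$. By Lemma A.1, there is a $K\Lambda$-Lipschitz map $\varphi_n:\mathbb R^d\to\mathbb R^d$, vanishing outside $B_2$, with $\int|\operatorname{div}\varphi_n-h_n|\le K/\Lambda$.

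Put $\phi_n:=(n\varphi_n(\cdot/n))*\theta_{\ell_n}$. This map is supported in the interior of $B_{3n}$, and

$$|\phi_n|\le K\Lambda n,\qquad|\partial\phi_n|\le K\Lambda,\qquad|\partial^2\phi_n|\le K\Lambda/\ell_n.\tag{4.5}$$

We have

$$\begin{aligned}n^d\int h_n^2=\int f_n(y)h_n(y/n)\,dy&\le\int f_n(y)(\operatorname{div}\varphi_n)(y/n)\,dy+Kn^d/\Lambda\\&=\sum_xf_n(x)\operatorname{div}\phi_n(x)+Kn^d/\Lambda+o(n^d).\end{aligned}\tag{4.6}$$

In the last step we used (4.4) to insert the convolution, and (4.5) to replace the integral by a sum.

*Step 4. Summation by parts.* Consider

$$I_n:=\sum_{i=1}^d\sum_{x,z}j^i_z(T_x\omega)\,f_n(x)\big(\phi^i_n(x+z)-\phi^i_n(x)\big).$$

Only edges with an endpoint in $B_{3n}$ contribute, so the sum converges absolutely by (4.1).

Replace the last factor by $\sum_kz_k\partial_k\phi_n^i(x)$. By (4.5) and the antisymmetry of $j^i$, the error is at most

$$K\Lambda\sum_{x\in B_{3n}}\sum_{i,z}|j^i_z(T_x\omega)|\,|z|\min\{1,|z|/\ell_n\}.$$

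This is $o(n^d)$ by (4.1) and the ergodic theorem. The sequences $f_n\partial_k\phi_n^i$ are slowly varying by (4.3) and (4.5). Applying Lemma 4.2 to $a=\sum_zz_kj_z^i$, which has mean $\delta_{ik}$, we obtain

$$I_n=\sum_xf_n(x)\operatorname{div}\phi_n(x)+o(n^d).\tag{4.7}$$

On the other hand, (4.1) gives $\sum_{x,z}j^i_z(T_x\omega)(g(x+z)-g(x))=0$ for every finitely supported $g$. Taking $g=f_n\phi_n^i$, we find

$$I_n=-\sum_i\sum_{x,z}j^i_z(T_x\omega)\,\phi^i_n(x+z)\big(f_n(x+z)-f_n(x)\big).$$

By (2.3), (4.2) and (4.5), it follows that $|I_n|\le K\Lambda\sum_{x\in B_{3n}}\sum_{i,z}|j^i_zF'_z|(T_x\omega)$. Hence

$$\limsup_nn^{-d}|I_n|\le K\Lambda\sum_i\|J^i\|\,\|F'\|\le K/\Lambda.\tag{4.8}$$

*Step 5. Conclusion.* By (4.6)–(4.8), $\limsup\int h_n^2\le K/\Lambda$. The difference $\psi_F-\psi_{F'}$ is bounded, so $f_n=O(1/n)$ on at least half of $B_n$. Therefore $\limsup\bar f_n^{\,2}\le K/\Lambda$.

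Replacing $\psi_{F'}$ by $\psi_F$ changes $\bar f_n$ by $O(1/n)$. Letting $\Lambda\to\infty$ and repeating the argument for $-F$, we get

$$n^{-d}\sum_{x\in B_n}\min\{1,|\psi_F(x,\omega)-m_n|/n\}\longrightarrow0.$$

Comparing this statement for $n$ and for $\lceil n/2\rceil$ on the smaller box gives $|m_n-m_{\lceil n/2\rceil}|=o(n)$. Iteration gives $m_n=o(n)$, which completes the proof. □

**Corollary 4.3.** *Under* (c) *and* (d) *there is a set $G$ with $\mathbb Q(G)>0$ and the following property. For a.e. $\omega$ and every $\varepsilon>0$, all but finitely many $x$ with $T_x\omega\in G$ satisfy $|\chi(x,\omega)|\le\varepsilon|x|$.*

**Proof.** Let $\rho_n(\omega)$ be the average of $\min\{1,|\chi(y,\omega)|/n\}$ over $y\in B_n$. By Proposition 4.1 and Egorov's theorem, $\rho_n\to0$ a.s., and the convergence is uniform on some set $G$ with $\mathbb Q(G)>0$.

Let $T_x\omega\in G$, $r:=|x|_\infty\geq1$ and $n:=2r$. For $y\in B_r$, both $y$ and $y-x$ lie in $B_n$, and

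$$\chi(x,\omega)=\chi(y,\omega)-\chi(y-x,T_x\omega).$$

Averaging over $y\in B_r$ gives

$$\min\{1,|\chi(x,\omega)|/n\}\le2^d\Big(\rho_n(\omega)+\sup_G\rho_n\Big).$$

The right side tends to zero as $|x|\to\infty$. □

## 5. Proofs of Theorems 1.1 and 1.2

Assume (c). By Lemma 2.1 and (2.3), $N_n:=X_n+\chi(X_n,\omega)$ is a square integrable martingale under $P_{0,\omega}$, for $\mathbb Q$-a.e. $\omega$. By the ergodic theorem, the averages of the conditional covariance matrices of its increments converge a.s. to

$$A:=\int\sum_zp_z(\omega)\,\big(z+\chi(z,\omega)\big)\big(z+\chi(z,\omega)\big)^T\,\mathbb Q(d\omega).\tag{5.1}$$

The same theorem, applied to the increments larger than a fixed level which then tends to infinity, gives the conditional Lindeberg condition. By the martingale functional central limit theorem [19], the quenched invariance principle holds for $(N_n)$ with covariance matrix $A$. It therefore holds for $(X_n)$ provided that, for $\mathbb Q$-a.e. $\omega$,

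$$n^{-1/2}\max_{m\le n}|\chi(X_m,\omega)|\longrightarrow0\quad\text{in }P_{0,\omega}\text{-probability}.\tag{5.2}$$

**Proof of Theorem 1.1.** Take $G$ from Corollary 4.3, and let $\varepsilon>0$. Since $|x|\le|x+\chi(x,\omega)|+|\chi(x,\omega)|$, there is a finite $K_\varepsilon(\omega)$ such that

$$|\chi(x,\omega)|\le\varepsilon|x+\chi(x,\omega)|+K_\varepsilon(\omega)\qquad\text{whenever }T_x\omega\in G\text{ or }x=0.$$

We use this at $x=X_{t(m)}$. Since $\kappa(\chi^k)=\kappa(\Pi^k)<\infty$, Proposition 3.2 applies to each $\chi^k$. Hence, almost surely,

$$\max_{m\le n}|\chi(X_m,\omega)|\le\varepsilon\max_{m\le n}|N_m|+K_\varepsilon(\omega)+o(\sqrt n).$$

The variables $n^{-1/2}\max_{m\le n}|N_m|$ are tight under $P_{0,\omega}$, and $\varepsilon$ is arbitrary. This proves (5.2). Finally,

$$\xi\cdot A\xi=\Big\|\sum_k\xi_k(\Pi^k+\chi^k)\Big\|^2\ge\sigma(\xi)>0\qquad\text{for }\xi\ne0.\qquad\square$$

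**Proof of Theorem 1.2.** By Lemma B.1, both (c) and the hypothesis of Lemma 3.1 hold. Statement 1 thus implies statement 2 by Theorem 1.1. Statement 2 implies statement 3 by integration over $\omega$.

If (d) fails, then $\xi\cdot\Pi\in\mathcal H_\nabla$ for some $\xi\ne0$, and Lemma 3.1 gives $\xi\cdot X_n/\sqrt n\to0$ in $L^2(\mathbf P)$. The annealed law is equivalent to $\mathbf P$, so statement 3 fails. □

## 6. The reversible case

Without (d) the corrector may grow linearly, so Section 4 is of no use. We replace it by a recursion for the quenched second moments.

**Proposition 6.1.** *Suppose that the weights are reversible, and let $F\in\mathcal H_\nabla$. Then, for $\mathbb Q$-a.e. $\omega$, $n^{-1/2}\max_{m\le n}|S_m(F)|\to0$ in $P_{0,\omega}$-probability.*

Theorem 1.3 follows at once. Assumption (c) is automatic, and the proposition gives (5.2). Moreover, $\Pi^k+\chi^k\perp\mathcal H_\nabla$ by (2.2), so $\xi\cdot A\xi=\sigma(\xi)$.

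**Proof.** Replacing $c_z$ by $(c_z+M\mathbf 1_{\{z=0\}})/2$ leaves $\mathbb Q$ and $\mathcal H_\nabla$ unchanged. The new walk traces the same path at asymptotically half the speed. We may therefore assume that $0\le R\le I$ as a self-adjoint operator. Write

$$S_n:=S_n(F),\quad b_n(\omega):=E_{0,\omega}S_n,\quad\beta_k:=2^{-k/2}b_{2^k},\quad q_k(\omega):=2^{-k}E_{0,\omega}S_{2^k}^2.$$

Lemma 3.1 gives $\|q_k\|_1\to0$. The main task is to show that $q_k\to0$ a.s.

*Step 1. The means.* Let $f:=DF$, so that $b_n=\sum_{m<n}R^mf$. Since $\kappa(F)<\infty$, we have $f=(I-R)^{1/2}w$ for some $w\in L^2(\mathbb Q)$. For $0\le\lambda<1$,

$$\sum_m\lambda^{2m}(1-\lambda)\le1,\qquad\sum_k\frac{(1-\lambda^{2^k})^2}{2^k(1-\lambda)}\le\sum_k\min\Big\{2^k(1-\lambda),\frac1{2^k(1-\lambda)}\Big\}\le4.$$

By the spectral theorem, the first bound gives $\sum_m(R^mf)^2<\infty$ a.s. The Cauchy–Schwarz inequality and the second bound then yield

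$$b_n=o(\sqrt n)\quad\mathbb Q\text{-a.s.},\qquad\sum_k\|\beta_k\|_2^2<\infty.\tag{6.1}$$

*Step 2. Doubling the time.* Put $g_k:=1/(1+q_k)$. In this step we fix $k$ and mostly omit it from the notation. Let $n:=2^k$ and $a:=S_n/\sqrt n$. For a function $u$ on $\Omega$, write $u$ for $u(\overline\omega_0)$ and $u'$ for $u(\overline\omega_n)$. We abbreviate $E_{0,\omega}$ to $E$, so that $Ea=\beta$ and $Ea^2=q$.

By (2.1), the law under $\mathbf P$ is invariant under the *swap*

$$(\overline\omega_0,\overline\omega_n,a)\longmapsto(\overline\omega_n,\overline\omega_0,-a).$$

The Markov property gives

$$q_{k+1}=\tfrac12(q+Eq')+\gamma,\qquad\text{where }\gamma:=E[a\beta']\text{ satisfies }\gamma^2\le q\,E\beta'^2.$$

Put $h:=1/(1+\frac12(q+Eq'))$. Then $0<g,h\le1$, $gq\le1$ and $hq\le2$. Expanding $g_{k+1}=1/(h^{-1}+\gamma)$, we get

$$g_{k+1}=h-h^2\gamma+h^2\gamma^2g_{k+1},\qquad\|h^2\gamma^2g_{k+1}\|_1\le2\|\beta\|_2^2.\tag{6.2}$$

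Since $h^{-1}=\frac12(1/g+E[1/g'])$, we have

$$\Delta:=\frac{g+Eg'}2-h=\frac{(g-h)^2}{2g}+E\,\frac{(g'-h)^2}{2g'}\ge0.\tag{6.3}$$

Let $\delta^2:=\|\Delta\|_1$. Applying $(x+y)^2\le2x^2+2y^2$, stationarity and the swap to (6.3), we obtain

$$\mathbf E(g'-g)^2\le4\delta^2,\qquad\mathbf E\,\frac{(h'-h)^2}{g}=\mathbf E\,\frac{(h'-h)^2}{g'}\le4\delta^2.\tag{6.4}$$

Moreover, $\mathbf E[ga^2\beta^2]=\mathbf E[gq\beta^2]\le\|\beta\|_2^2$. The swap and the Cauchy–Schwarz inequality thus give

$$\mathbf E|(h'-h)a\beta'|=\mathbf E|(h'-h)a\beta|\le2\delta\|\beta\|_2.\tag{6.5}$$

The variable $\Theta:=hh'a(\beta+\beta')$ is odd under the swap, and $\|\Theta\|_2\le2\|ha\beta\|_2\le3\|\beta\|_2$. Its quenched mean is

$$E\Theta=h^2\gamma+h^2\beta^2+E\big[h(h'-h)a(\beta+\beta')\big].\tag{6.6}$$

Put $Z_k:=\frac12(g'-g)-\Theta$ and $\zeta_k:=EZ_k$. Combining (6.2)–(6.6), we arrive at

$$g_{k+1}-g_k=\zeta_k-\Delta_k+r_k,\tag{6.7}$$

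where $Z_k$ is odd under the swap and

$$\|r_k\|_1\le3\|\beta_k\|_2^2+4\delta_k\|\beta_k\|_2,\qquad\|Z_k\|_2\le\delta_k+3\|\beta_k\|_2.$$

Oddness gives $\int\zeta_k\,d\mathbb Q=0$. Integrating (6.7), we therefore find

$$\delta_k^2\le\int(g_k-g_{k+1})\,d\mathbb Q+\tfrac12\delta_k^2+11\|\beta_k\|_2^2.$$

The integrals telescope, and $0<g_k\le1$. By (6.1), it follows that

$$\sum_k\big(\delta_k^2+\|r_k\|_1+\|Z_k\|_2^2\big)<\infty.\tag{6.8}$$

*Step 3. Almost sure convergence.* Let $\mathcal A_k:=2^{-k}\sum_{m<2^k}R^m$. By (6.7),

$$g_k=(I-\mathcal A_k)g_k+\sum_{j<k}\mathcal A_k\zeta_j+\mathcal A_k\Big(g_0+\sum_{j<k}(r_j-\Delta_j)\Big).\tag{6.9}$$

Since $0\le I-\mathcal A_k\le I-R^{2^k}\le I$, the bound (6.4) gives

$$\|(I-\mathcal A_k)g_k\|_2^2\le\langle g_k,(I-R^{2^k})g_k\rangle_{\mathbb Q}\le2\delta_k^2.$$

By (6.8), the first term in (6.9) tends to zero a.s.

For the second term, let $j<k$, $\|u\|_2=1$ and $v:=\mathcal A_ku$. Since $Z_j$ is odd,

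$$\langle u,\mathcal A_k\zeta_j\rangle_{\mathbb Q}=\tfrac12\,\mathbf E\big[(v(\overline\omega_0)-v(\overline\omega_{2^j}))Z_j\big].$$

By telescoping, the operator $(I-R^{2^j})\mathcal A_k$ has norm at most $2^{j-k+1}$. Hence

$$\mathbf E\big(v(\overline\omega_0)-v(\overline\omega_{2^j})\big)^2=2\langle v,(I-R^{2^j})v\rangle_{\mathbb Q}\le2^{j-k+2},$$

and so $\|\mathcal A_k\zeta_j\|_2\le2^{(j-k)/2}\|Z_j\|_2$. By (6.8) and Young's convolution inequality, the $L^2$ norms of the second term in (6.9) are square summable in $k$. This term also tends to zero a.s.

For the third term we use Hopf's ergodic theorem, by which $\mathcal A_ku\to\int u\,d\mathbb Q$ a.s. for every $u\in L^1(\mathbb Q)$. For fixed $l$, the contribution of $g_0$ and of the indices $j<l$ converges a.s. The remainder is bounded by $\mathcal A_k\sum_{j\ge l}(|r_j|+\Delta_j)$, whose limit is arbitrarily small for large $l$ by (6.8).

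Thus $g_k$ converges a.s. Since $\|q_k\|_1\to0$, its limit is $1$, and $q_k\to0$ a.s.

*Step 4. The maximum.* Let $n=2^k$. The process $S_m+b_{n-m}(\overline\omega_m)$, $0\le m\le n$, is a $P_{0,\omega}$-martingale with terminal value $S_n$. By Doob's inequality,

$$E_{0,\omega}\max_{m\le n}\big(S_m+b_{n-m}(\overline\omega_m)\big)^2\le4nq_k(\omega)=o(n).$$

By (6.1) and Egorov's theorem, $\max_{l\le n}|b_l|=o(\sqrt n)$ uniformly on some set $G$ with $\mathbb Q(G)>0$. For this set, $n^{-1/2}\max_{m\le n}|S_{t(m)}|\to0$ in $P_{0,\omega}$-probability. Proposition 3.2 now gives the claim along $n=2^k$. The monotonicity of the maximum extends it to all $n$. □

**Remark 6.2.** The lattice plays no role in this proof. Let $(\eta_n)$ be any stationary, ergodic and reversible Markov chain with transition operator $R$, and let $f\in(I-R)^{1/2}L^2$. Take for $\mathcal H$ the antisymmetric square integrable functions of $(\eta_0,\eta_1)$, and let $DF$ be the conditional mean of $F$ given $\eta_0$.

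The proof of Lemma 2.1 gives $F\in\mathcal H_\nabla$ such that $\sum_{k<n}f(\eta_k)+S_n(F)$ is a martingale. Section 3 and Proposition 6.1 apply unchanged. Hence the Kipnis–Varadhan invariance principle [20] for $\sum_{k<n}f(\eta_k)$ holds from almost every starting point. This is the conjecture recorded in [25], Section 2.2. Cuny and Peligrad [13] proved the central limit theorem from almost every starting point under a stronger spectral condition.

## Appendix A. The divergence equation

The following lemma is an instance of the Lipschitz truncation method [1].

**Lemma A.1.** *There is $K=K(d)$ with the following property. Let $\Lambda\ge K$, and let $h:\mathbb R^d\to[-1,1]$ be measurable, vanish outside $B_1$ and have integral zero. Then there is a $K\Lambda$-Lipschitz map $\varphi:\mathbb R^d\to\mathbb R^d$, vanishing outside $B_2$, with $\int|\operatorname{div}\varphi-h|\le K/\Lambda$.*

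**Proof.** By Bogovskiĭ's theorem [12], there is $v\in H_0^1((-1,1)^d;\mathbb R^d)$ with $\operatorname{div}v=h$ and $\int|\partial v|^2\le K$. Extend $v$ by zero, and let $m$ be the centered Hardy–Littlewood maximal function of $|\partial v|$. Then $\int m^2\le K$, and $m\le K$ outside $B_2$. For $x,y$ outside a null set, we have the standard inequality (see [18])

$$|v(x)-v(y)|\le K|x-y|\,(m(x)+m(y)).$$

The set $O:=\{m>\Lambda\}$ lies in $B_2$ and has measure at most $K\Lambda^{-2}$. Outside $O$ and the null set, $v$ is $K\Lambda$-Lipschitz. Let $\varphi$ be a Lipschitz extension of this restriction. It vanishes outside $B_2$, and $\partial\varphi=\partial v$ a.e. outside $O$. Hence

$$\int|\operatorname{div}\varphi-h|\le(K\Lambda+1)|O|\le K/\Lambda.\qquad\square$$

## Appendix B. Some calculations for the examples

**Lemma B.1.** *Suppose that the weights are given by* (1.1).

1. *The first condition in* (1.3) *implies* (b) *and* (c).
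2. *If* (b) *holds and $n_i\le L$ for all $i$, then $\kappa(F)\le L\|F\|$ for all $F\in\mathcal H_\nabla\cup\{\Pi^1,\dots,\Pi^d\}$.*

**Proof.** Write $C_i=(z_{i,0},\dots,z_{i,n_i})$. For a family $(H_z)$ of random variables, let $H_{i,j}:=H_{z_{i,j}-z_{i,j-1}}\circ T_{z_{i,j-1}}$. The invariance of $\mathbb P$ gives

$$\mathbb E\sum_zc_zH_z=\sum_i\mathbb E\Big[W_i\sum_{j=1}^{n_i}H_{i,j}\Big].\tag{B.1}$$

Taking $H_z=1+|z|^2$ shows that the first condition in (1.3) implies (b).

Let $F\in\mathcal H_\nabla\cup\{\Pi^1,\dots,\Pi^d\}$ and $\Psi_{i,j}:=F_{i,1}+\dots+F_{i,j}$. On $\{W_i>0\}$ we have $\Psi_{i,0}=\Psi_{i,n_i}=0$. For bounded $u$, summation by parts along each cycle gives

$$\mathbb E\Big[u\sum_zc_zF_z\Big]=-\sum_i\mathbb E\Big[W_i\sum_j(\nabla u)_{i,j}\Psi_{i,j}\Big].$$

By the Cauchy–Schwarz inequality and (B.1), it follows that

$$\kappa(F)^2\le\sum_i\mathbb E\Big[W_i\sum_j\Psi_{i,j}^2\Big].$$

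For $F=\Pi^k$ we have $|\Psi_{i,j}|\le\operatorname{diam}(C_i)$, which proves the first claim. If $n_i\le L$, then $\sum_j\Psi_{i,j}^2\le L^2\sum_jF_{i,j}^2$, which proves the second. □

**Lemma B.2.** *Suppose that, for each $k$, the graph of the environment a.s. contains a measurably chosen self-avoiding path $\gamma_k$ from $0$ to $e_k$ such that*

$$K_k:=\sum_{x,z}\Big(\mathbb E\big[\mathbf 1_{\{(x,x+z)\in\gamma_k\}}/(s_z\circ T_x)\big]\Big)^{1/2}<\infty,$$

*where $0/0:=0$. Then the graph is connected and* (d) *holds.*

**Proof.** Connectedness follows from stationarity. The sum of $F:=\xi\cdot\Pi+\nabla u$ along $\gamma_k$ equals $\xi_k+u\circ T_{e_k}-u$, which has mean $\xi_k$. Applying the Cauchy–Schwarz inequality to each edge gives $|\xi_k|\le K_k\|F\|$. □

We can now check Examples (i)–(v). Lemma B.2 applies with the following paths.

- In (i)–(iii), take the single edge $(0,e_k)$.
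- In (iv), the assumptions provide paths in a fixed box whose edge weights are bounded below.
- In (v), follow the diagonal from $0$ to the first point $(l,l)$, $l\ge0$, at which the chosen triangle of the square $(l,l)+[0,1]^2$ contains the edge to $(l,l)+e_k$. Cross this edge and return to $e_k$ along the parallel diagonal. All edges used have $s\ge1/2$, and $l$ has a geometric law.

Assumptions (b) and (c) follow from Lemma B.1 in (i), (iv) and (v). In (ii) and (iii), (b) is assumed. In (ii), (c) follows from reversibility. In (iii), it follows from (2.2), the Cauchy–Schwarz inequality and the identity

$$\mathbb E[u(c_z-s_z)]=-\tfrac12\,\mathbb E\sum_yh_{z,y}\nabla_yu.$$

**Example B.3.** *Theorem 1.1 fails for model* (i) *if the exponent $2$ in* (1.3) *is replaced by any $\alpha<2$.* We use a shear flow of Matheron–de Marsily type.

Divide the rows of $\mathbb Z^2$ into blocks by a stationary renewal process in which a block has $2l$ rows with probability proportional to $l^{-4}$. Consider a block with rows $1,\dots,2l$. For each $k\le l$, give weight $1/l$ to the counterclockwise boundary of every rectangle of width $l$ with bottom row $k$ and top row $2l+1-k$. Then add cycles of length two so that every vertical edge has weight one in both directions.

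The walk moves up, down or horizontally with probability $1/3$ each. Its horizontal step $v(y)$ in row $y$ is $+1$ in the lower half of a block and $-1$ in the upper half. We have $M=3$ and $s_{e_k}\ge1/2$. The block containing the origin has $2l$ rows with probability proportional to $l^{-3}$. Hence (1.3) holds with every exponent $\alpha<2$ in place of $2$.

Define $H$ by $H(y)-H(y-1)=v(y)$, with $H=0$ on the top row of each block. Then $\mathbb EH(0)<\infty=\mathbb EH(0)^2$. Define $\phi$ by $\phi(0):=0$ and $\phi(y+1)-\phi(y):=\mathbb EH(0)-H(y)$. The process $N_n:=X_n\cdot e_1+\phi(X_n\cdot e_2)$ is a martingale. By the ergodic theorem, almost surely,

$$\phi(y)=o(|y|),\qquad n^{-1}\sum_{k<n}(N_{k+1}-N_k)^2\longrightarrow\infty.$$

Fix $r>0$, and let $\tau_n$ be the exit time of the walk from the ball of radius $r\sqrt n$. For large $n$,

$$E_{0,\omega}\sum_{k<n\wedge\tau_n}(N_{k+1}-N_k)^2=E_{0,\omega}N_{n\wedge\tau_n}^2\le4r^2n.$$

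It follows that $P_{0,\omega}(\tau_n\ge n)\to0$ for every $r$. The rescaled paths are therefore not tight.
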